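# Harder–Narasimhan limits of the J-flow, generalized Monge–Ampère flows and the dHYM flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of generalized Monge–Ampère flows, including the J-flow, and of the supercritical deformed Hermitian–Yang–Mills (dHYM) flow on compact Kähler manifolds. No stability or cone condition is assumed. The distribution of the slope converges to a Harder–Narasimhan measure computed from intersection numbers on blow-ups. This gives an Atiyah–Bott formula for the infimum of every convex moment-map energy. The flows converge, smoothly off a proper analytic set, to a unique singular solution of extremal slope. We also prove, in every dimension, the Datar–Mete–Song conjecture on the unstable dHYM equation.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, and put $\beta=[\omega]$. Let $\chi$ be a smooth closed real $(1,1)$-form with class $\alpha$. Write $dd^c=i\partial\bar\partial$ and $\chi_u=\chi+dd^cu$. The eigenvalues of a $(1,1)$-form $A$ with respect to $\omega$ are $\lambda_1\ge\dots\ge\lambda_n$. We study the equation $p(A)=s\,q(A)$ in two cases.

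* **(M)** $p(A)=A^n$ and $q(A)=\sum_{k=1}^n b_kA^{n-k}\wedge\omega^k$, where $b_k\ge0$ and $b_1+\dots+b_{n-1}>0$. A form is *admissible* if $A>0$. We assume that $\alpha$ is Kähler and put $I=(0,\infty)$.
* **(H)** $p(A)+iq(A)=(A+i\omega)^n$. A form is *admissible* if $\Theta(A)=\sum\operatorname{arccot}\lambda_j<\pi$. We put $I=\mathbb R$.

On admissible forms $q>0$, and the *slope* $f=p/q$ takes values in $I$. For admissible $\chi$, consider
$$\dot u=g(f(\chi_u)),\qquad u|_{t=0}=0.\tag{1}$$
In (M) we take $g=\log$ or $g(x)=-1/x$. Up to an additive constant these are Sun's flow with constant coefficients [Sun] and the generalized J-flow. The J-flow is the case $q=nA^{n-1}\wedge\omega$. In (H) we take $g(x)=x$, the flow of Fu–Yau–Zhang [FYZ].

### Previous results

Under a cone (subsolution) condition these flows converge to smooth solutions [SW, FLM, CS, Sun, FYZ]. The cone condition is equivalent to numerical stability [Ch, DP, So, CLT, FM1]. In the semistable case, Murakami [Mu] constructed weak solutions; see [FM2, FYZZ, FLZZ] for further work on that case.

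For unstable classes, Datar–Mete–Song [DMS] found canonical singular solutions of the J-equation and the dHYM equation on surfaces, and conjectured their existence in all dimensions. They also proposed that the J-flow obeys a Harder–Narasimhan theory, and computed its limiting energy under Calabi symmetry. For the J-equation, X. Fu [Fu] characterized semistability by the minimal slope. Liu [Liu] then proved the existence conjecture and the convergence of the J-flow off an analytic set, and suggested that his ideas might extend to dHYM.

### Results

Put $P^s=p-sq$, viewed as a polynomial in $A$ and $\omega$, and $P^s_k=\frac{k!}{n!}\partial_A^{\,n-k}P^s$. In (H),
$$P_k^s=\operatorname{Re}(A+i\omega)^k-s\operatorname{Im}(A+i\omega)^k.$$

Consider classes $L=\pi^*\alpha-\{D\}$, where $\pi:Y\to X$ is a modification by a Kähler manifold and $D$ is an effective $\mathbb R$-divisor. Intersection numbers such as $p(L)$ are formed with $\pi^*\beta$ in place of $\omega$.

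* $L$ is *$s$-nef* if $P_k^s(L)\cdot\gamma^{\dim V-k}\cdot V\ge0$ for all irreducible subvarieties $V\subseteq Y$, all Kähler classes $\gamma$ and all $1\le k\le\dim V$.
* $L$ is *semistable* if $q(L)\neq0$ and $L$ is $\mu(L)$-nef, where $\mu(L)=p(L)/q(L)$.
* $L$ is a *subclass* of $\alpha$ if, in (M), it is nef, and if, in (H), it is $s$-nef for some $s$.

Define
$$\mathcal V(s)=\sup_{L\text{ subclass}}\big(p(L)-s\,q(L)\big)_+,\qquad s\in I .$$
This is the support function, in the direction $(1,-s)$, of the convex hull of $0$ and the points $(p(L),q(L))$. That hull is the analogue of the Harder–Narasimhan polygon. Below, $A$ ranges over the smooth admissible forms in $\alpha$.

**Theorem A.** *Let $\chi$ be admissible. Then (1) has a solution $u_t$ for all $t\ge0$, and $\nu=\mathcal V''$ is a compactly supported positive measure on $I$. Write $\chi_t=\chi_{u_t}$.*

1. *The push-forward of $q(\chi_t)$ by $f(\chi_t):X\to I$ converges weakly to $\nu$.*
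2. *For every convex $\Phi:I\to\mathbb R$,*
$$\lim_{t\to\infty}\int_X\Phi(f(\chi_t))\,q(\chi_t)=\inf_A\int_X\Phi(f(A))\,q(A)=\int\Phi\,d\nu .$$
3. *$\min\operatorname{supp}\nu=\sup_A\min_Xf(A)$ and $\max\operatorname{supp}\nu=\inf_A\max_Xf(A)$.*

**Theorem B.** *In (M), let $s_*$ be the supremum of $\mu(L)$ over big and nef $L$. In (H), assume that $\alpha$ has a subclass, and let $s_*$ be the supremum of $\mu(L)$ over semistable $L$. Then $s_*\in I$, and the following hold.*

1. *There is exactly one closed current $T_*\in\alpha$, bounded below by a smooth form, whose absolutely continuous part is admissible with $f\ge s_*$ almost everywhere.*
2. *$T_*$ is smooth outside a proper analytic set $Z$, and $p(T_*)=s_*q(T_*)$ there. Hence this equation holds on $X$ for non-pluripolar products.*
3. *For every admissible $\chi\in\alpha$, we have $\chi_t\to T_*$ as currents and in $C^\infty_{\rm loc}(X\setminus Z)$. Moreover $s_*=\max\operatorname{supp}\nu$.*

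Theorem A is the analogue of the Atiyah–Bott description of the Yang–Mills infimum [AB]. It accounts for the energy that concentrates on $Z$, which the limit $T_*$ does not record. To my knowledge it is new even for the J-flow. In that case it computes the infimum of Donaldson's moment-map energy, and in (H) it computes the infimum of the dHYM volume:
$$\inf_A\int_X(\operatorname{tr}_A\omega-c)^2A^n=\int\frac{(1-cx)^2}{x}\,d\nu,\qquad \inf_A\int_X|(A+i\omega)^n|=\int\sqrt{1+x^2}\,d\nu .$$
Since $\nu$ has barycentre $\mu(\alpha)$, part 3 also shows that $\max\operatorname{supp}\nu=\mu(\alpha)$ forces $\alpha$ to be semistable, as in [Fu].

For the J-equation, Theorem B is Liu's theorem. For unstable classes and the other equations, it was previously known only in special cases, such as existence and uniqueness on surfaces. In (H), $s_*$ is the number $\cot\theta_{\min}$ of [DMS], so parts 1 and 2 prove their dHYM conjecture. They do not require a smooth admissible form in $\alpha$. As on surfaces, uniqueness refers to a fixed branch of the equation; see the remark ending §7.

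The proof has three main ingredients: a Bergman regularization preserving arbitrary convex positivity conditions (§3), the independence of the limiting slope distribution from the initial form (§6), and a penalized flow that turns a Morse inequality into an equality (§8).

## 2. Linear algebra and weak subsolutions

A *positivity condition* is a nonempty, closed, convex, unitarily invariant set $\mathcal K$ of Hermitian matrices that is bounded below and stable under adding semipositive matrices. Using $\omega$-unitary frames, we regard it as a condition on $(1,1)$-forms. The letter $K$ denotes a large constant such that the forms under discussion satisfy $A+K\omega\ge\omega$. Put
$$\Gamma_s=\{A\text{ admissible}: f(A)\ge s\},\qquad \mathcal C_s=\{A:P^s_k(A)\ge0\text{ for }1\le k<n\}.$$
We have $P_0^s=1$ and
$$P^s_k(A+B)=\sum_j\tbinom kjP^s_j(A)\wedge B^{k-j}.\tag{2}$$
Put $c_k=b_k/\binom nk$ in (M), and write $s=\cot\theta$ with $0<\theta<\pi$ in (H). For diagonal $A$, the coefficient of $P^s_{|J|}(A)/|J|!$ on the coordinate plane $J$ is, respectively,
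$$\prod_{j\in J}\lambda_j\Big(1-s\sum_kc_k\sigma_k(1/\lambda_J)\Big),\qquad \prod_{j\in J}|\lambda_j+i|\;\frac{\sin(\theta-\sum_{j\in J}\operatorname{arccot}\lambda_j)}{\sin\theta}.\tag{3}$$

It follows that $\Gamma_s=\{P_k^s\ge0,\ 1\le k\le n\}$. One inclusion is read from (3). For the other, (2) gives $P^s>0$ on the ray $A+t\omega$, $t>0$. This ray lies in $\Gamma_s$ for large $t$ and so cannot cross $\partial\Gamma_s$. Likewise, $A\in\mathcal C_s$ exactly when every $(n-1)$-tuple of eigenvalues satisfies the inequalities defining $\Gamma_s$.

The admissible set is convex and $g\circ f$ is concave on it ([Sun, §2.2], [CLT, Proposition 2.1]; see also Lemma 9). Hence $\Gamma_s\subset\mathcal C_s$ are positivity conditions, and both decrease with $s$.

**Lemma 1.** *Fix $s\in I$ and $\varepsilon>0$.*

(a) *Let $A_R\le A$ be obtained by replacing each $\lambda_j$ by $\min(\lambda_j,R)$. For a positivity condition $\mathcal K$ and all large $R$, $A\in\mathcal K$ implies $A_R+\varepsilon\omega\in\mathcal K$.*

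(b) *There are $\delta,R>0$ such that $\Gamma_s+\varepsilon\omega\subset\Gamma_{s+\delta}$, $\ \mathcal C_s+\varepsilon\omega\subset\mathcal C_{s+\delta}$, and $\mathcal C_s+\varepsilon\omega+R\Pi\subset\Gamma_s$ for every rank-one orthogonal projection $\Pi$.*

(c) *If $r,s'\in I$ and $r<s$, then $(1-\eta)\Gamma_s+\eta\,\mathcal C_{s'}\subset\Gamma_r$ for small $\eta>0$.*

(d) *There is $e_0>0$ such that $P^s\le-e_0\omega^n$ on $\partial\mathcal C_s$.*

*Proof.* (a) By Dickson's lemma, the eigenvalue vectors of $\mathcal K$ lying in $(\varepsilon\mathbb Z)^n$ have finitely many minimal elements. Let $R$ bound their entries, and round the eigenvalues of $A$ up to this lattice.

(b) By (a), it suffices to treat $A$ in a compact set. By (2), $P_k^s(A+\varepsilon\omega)\ge\varepsilon^k\omega^k$ for the relevant $k$. Continuity in $s$ gives the first two inclusions. Adding $R\Pi$ increases $P^s$ by $nR\,P^s_{n-1}\wedge\Pi$, which gives the third.

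(c) In (M), $f((1-\eta)A)\ge(1-\eta)^nf(A)$. In (H), $\Theta((1-\eta)A-\eta K\omega)\le\Theta(A)+C\eta$.

(d) On $\partial\mathcal C_s$, (3) vanishes for some $J$ with $|J|=n-1$. In (H) this gives $P^s/\omega^n=-\prod_J|\lambda_j+i|/\sin\theta\le-1$. In (M) it gives $P^s/\omega^n=-s\sum c_k\sigma_{n-k}(\lambda_J)$. Choose $k<n$ with $c_k>0$. Since $sc_k\sigma_k(1/\lambda_J)\le1$, the AM–GM inequality bounds $\prod_J\lambda_j$ from below, and then bounds $\sigma_{n-k}(\lambda_J)$ from below. ∎

**Lemma 2.** *On an open set, let $\omega_j\to\omega$ smoothly, and let real currents $S_j\ge-K\omega_j$ converge weakly to $S$. Suppose that $(S_j)_{ac}\in\mathcal K$ with respect to $\omega_j$, outside sets $E_j$ whose measure tends to zero. Then $S_{ac}\in\mathcal K$ almost everywhere.*

*Proof.* The set $\mathcal K$ is a countable intersection of half-spaces $\operatorname{tr}(QA)\ge c$ with $Q\ge0$. In smoothly converging unitary frames, $\operatorname{tr}(QS_j)\ge c-C1_{E_j}$ as measures. Pass to the limit. ∎

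Let $\mathcal S(\mathcal K)$ be the set of quasi-psh functions $v$ with $(\chi_v)_{ac}\in\mathcal K$ almost everywhere, and put $\mathcal S_s=\mathcal S(\Gamma_s)$. These sets are convex, and by Lemma 2 they are $L^1$-compact modulo constants. They are also stable under $(u,v)\mapsto w=\log(e^u+e^v)$. Indeed, with $a=e^{u-w}$,
$$\chi_w\ge a(\chi_u)_{ac}+(1-a)(\chi_v)_{ac}+a(1-a)\,i\partial(u-v)\wedge\bar\partial(u-v).\tag{4}$$
For smooth functions this is an identity. The general case follows by local convolution and Fatou's lemma.

## 3. Regularization

Call a quasi-psh function $w$ *tame* if $Z_w=\{w=-\infty\}$ is analytic and there is a Kähler modification $\pi:Y\to X$, an isomorphism off $Z_w$, such that
$$\pi^*\chi_w=\chi'+[D].$$
Here $\chi'$ is smooth and $D$ is effective with support $\pi^{-1}(Z_w)$. Put $L_w=[\chi']$, so that $P^s(L_w)=\int_{X\setminus Z_w}P^s(\chi_w)$. If $w\in\mathcal S_s$, then $P_k^s(\chi')\ge0$ on $Y$ by continuity. Thus $L_w$ is $s$-nef, and it is a subclass in both cases.

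**Theorem 3.** *Let $\mathcal K$ be a positivity condition, $\varepsilon>0$ and $v\in\mathcal S(\mathcal K+\varepsilon\omega)$. Then there is a tame $w\in\mathcal S(\mathcal K)$ with $w\ge v$. If $\mathcal K=\Gamma_s$ and $a<\int_XP^s((\chi_v)_{ac}-\varepsilon\omega)$, we can also arrange that $P^s(L_w)>a$.*

We use Demailly's Bergman approximation [De]. Liu [Liu] showed, using Hörmander's estimate, that it preserves bounds on $\operatorname{tr}A^{-1}$. That estimate controls a harmonic mean of the curvature. The new point is that, after truncating and adding a large multiple of $\omega$, the harmonic mean is almost the arithmetic mean.

*Proof.* By Lemma 1(a), for large $R$ the bounded measurable form
$$B=((\chi_v)_{ac}-\varepsilon\omega)_R+\tfrac\varepsilon2\omega$$
takes values in $\mathcal K$, and $\chi_v\ge B+\frac\varepsilon2\omega$. For the last assertion, Fatou's lemma lets us assume $\int P^s(B)>a$.

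We construct tame functions $w_m\ge v-C$ with $\chi_{w_m}\ge B_m$, where $B_m\in\mathcal K$ and $B_m\to B$ almost everywhere. This suffices, by Fatou's lemma, because $P^s$ is nonnegative and monotone on $\Gamma_s$.

*Local estimate.* Take finitely many coordinate balls $U_j'\Subset U_j''\Subset U_j$ such that the $U_j'$ cover $X$. For a large constant $N$, write $\chi+N\omega=dd^ch_j$ near $\overline U_j$. Put $\phi=v+h_j$, so that
$$dd^c\phi\ge E:=B+(N+\tfrac\varepsilon2)\omega\ge\omega .$$
Let $\mathbf K_{j,m}$ be the diagonal Bergman kernel of $L^2(U_j,e^{-m\phi})$, and put $w_{j,m}=\frac1m\log\mathbf K_{j,m}-h_j$. The Ohsawa–Takegoshi theorem gives $w_{j,m}\ge v-C/m$.

Suppose $\mathbf K_{j,m}(z)>0$. Let $k_z$ be the unit reproducing kernel at $z$, and let $d\mu=|k_z|^2e^{-m\phi}dV$, a probability measure. Let $\ell$ be an affine holomorphic function vanishing at $z$. Then $\bar\ell k_z$ is orthogonal to all holomorphic $L^2$ functions, so Hörmander's estimate gives
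$$\int|\ell|^2d\mu\le\frac1m\int|d\ell|_E^2\,d\mu .\tag{5}$$
The estimate for measurable $E$ follows from the smooth case by convolving $\phi$. In particular, $\int|\zeta-z|^2d\mu(\zeta)\le C/m$.

The extremal formula for the Bergman metric is
$$\partial_\xi\bar\partial_\xi\log\mathbf K(z)=\sup\{|\partial_\xi F(z)|^2:F(z)=0,\ \|F\|=1\}/\mathbf K(z).$$
Test it with $F=\ell k_z/\|\ell k_z\|$, use (5), and optimize over $\ell$. In coordinates this gives
$$(\chi_{w_{j,m}}+N\omega)(z)\ge\Big(\int E^{-1}d\mu\Big)^{-1}.$$
Averaging in a smooth unitary frame instead changes the right side by $O_N(m^{-1/2})$. In that frame, $B_{j,m}(z):=\int B\,d\mu$ lies in $\mathcal K$. Since $B$ is bounded, expansion in powers of $1/N$ gives
$$\Big(\int E^{-1}d\mu\Big)^{-1}=N+\tfrac\varepsilon2+B_{j,m}+O(1/N).$$
Fixing $N$ large and then taking $m$ large, we obtain $\chi_{w_{j,m}}\ge B_{j,m}+\frac\varepsilon4\omega$.

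*Convergence.* Let $z$ be a Lebesgue point of $B$ and of the measure $dd^c\phi$, with $v(z)>-\infty$. Dilate by $\sqrt m$ about $z$. The dilated currents $m\,dd^c\phi$ converge to a constant form. On each fixed ball they therefore have potentials $\psi_m$ converging in $L^1_{\rm loc}$ to a smooth function.

The dilated measures $\mu$ have densities $|F_m|^2e^{-\psi_m}$ with $F_m$ holomorphic. Their mass is at most one and the $\psi_m$ are locally uniformly bounded above, so the $F_m$ are locally uniformly bounded. By the semicontinuity theorem of [DK], $e^{-\psi_m}$ is bounded in $L^2$ on each compact subset for large $m$. The densities are thus locally bounded in $L^2$, and they are tight by (5). Since $z$ is a Lebesgue point of $B$, it follows that $B_{j,m}(z)\to B(z)$.

*Gluing.* As in [De], $|w_{j,m}-w_{l,m}|\le C/m$ on $U_j''\cap U_l''$. To recall why, write $h_j-h_l=2\operatorname{Re}H$, with $H$ holomorphic, on a ball of fixed radius about $z$. Multiply an extremal function for $\mathbf K_{j,m}(z)$ by $e^{-mH}$ and a cutoff. Then correct it by solving $\bar\partial$ on $U_l$ with the extra weight $2n\log|\zeta-z|$. The value at $z$ is unchanged, and the norm is bounded independently of $m$.

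Choose smooth $\vartheta_j\le0$, equal to $0$ on $U'_j$ and to $-1$ near $\partial U_j''$. Choose $\delta>0$ with $\delta\,dd^c\vartheta_j\ge-\frac\varepsilon4\omega$. Let $w_m$ be the regularized maximum, with parameter $\delta/4$, of the functions $w_{j,m}+\delta\vartheta_j$ on $U_j''$. For large $m$ it is globally defined, and $\chi_{w_m}$ dominates a pointwise convex combination $B_m$ of the $B_{j,m}$.

Finally, the Bergman spaces generate the coherent multiplier ideal of the weight $e^{-mv}$. On a principalization of this ideal, with local generator $\sigma$, each $\mathbf K_{j,m}$ becomes $|\sigma|^2$ times a smooth positive function. The regularized maximum commutes with adding $\frac1m\log|\sigma|^2$ to all its entries. Hence $w_m$ is tame. ∎

**Corollary 4.** *Let $\chi$ be admissible, $s<r$, $v\in\mathcal S_r$ and $a<\int_XP^s((\chi_v)_{ac})$. Then there is a tame $w\in\mathcal S_s$ with $w\ge v$ and $P^s(L_w)>a$.*

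*Proof.* We may assume $v\le0$. Choose $\varepsilon>0$ such that $\chi-\varepsilon\omega$ is admissible. By Lemma 1(c), $(1-\eta)v\in\mathcal S(\Gamma_s+\eta\varepsilon\omega)$ for small $\eta$. Apply Theorem 3, using Fatou's lemma as $\eta\to0$. ∎

## 4. The extremal current

We use two known existence theorems. In both, $(Y,\omega)$ is any compact connected Kähler $n$-fold.

**(T)** *There is $e_1>0$, depending only on $n$, $s$ and the coefficients, with the following property. Let $A_0$ be a smooth closed form in the interior of $\Gamma_s$. Let $h\ge-e_1$ be smooth, with $\int h\,\omega^n=\int P^s(A_0)$. Then $P^s(A)=h\,\omega^n$ has a smooth solution $A\in[A_0]$ in the interior of $\mathcal C_s$.*

In (M) this is [DP, Theorem 2.1], whose proof does not use the projectivity assumed in that paper; see also [FM1]. The constant there also involves a lower bound for $\int A_0^n/\int\omega^n$, which is uniform on $\Gamma_s$ by AM–GM. In (H) it is [Ch, Proposition 5.5] for $n\ge4$. For $n\le3$ see [Ba], or take the product with a flat two-dimensional complex torus carrying a large constant form. By uniqueness, the solution on the product is translation invariant.

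**(N)** [Ch, Proposition 5.2] *In (H), let $L$ be a real $(1,1)$-class, $\gamma$ a Kähler class and $c>0$. Suppose that $P_d^s(L+t\gamma)\cdot V\ge c\int_V\omega^d$ for all $t\ge0$ and all $d$-dimensional subvarieties $V\subseteq Y$, $1\le d\le n$. Then $L$ contains a smooth form in the interior of $\Gamma_s$.*

Let $L=\pi^*\alpha-\{D\}$, and fix a Kähler form $\gamma$ on $Y$. Call $L$ *$s$-approximable* if for every $\delta>0$ there is $\omega_\delta=\pi^*\omega+\delta'\gamma$, with $0<\delta'\le\delta$, such that $L+\delta\gamma$ contains a smooth form in the interior of $\Gamma_s$ with respect to $\omega_\delta$.

**Lemma 5.** *If $w\in\mathcal S_s$ is tame, then $L_w$ is $s$-approximable. In (H), every $s$-nef $L$ is $s$-approximable.*

*Proof.* In the first case (2) gives $P_k^s(\chi'+\delta\gamma)\ge\delta^k\gamma^k$. Strict positivity persists when $\pi^*\omega$ is replaced by $\omega_\delta$ with $\delta'$ small.

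In the second case (2) gives $P_k^s(L+\delta\gamma)\cdot\gamma^{d-k}\cdot V\ge\delta^k\gamma^d\cdot V$. Replacing $\pi^*\omega$ by $\omega_\delta$ changes the left side by $O(\delta')\,\gamma^d\cdot V$, uniformly in $V$. Expanding in $t$ by (2) now verifies the hypothesis of (N). ∎

**Lemma 6.** *If $L$ is $s$-approximable, then $\mathcal S_s\neq\emptyset$, and $P^s(L)\le\int_XP^s(\chi)_+$ for every smooth $\chi\in\alpha$.*

*Proof.* Work on $(Y,\omega_\delta)$. Take a smooth volume form $\Omega>P^s(\pi^*\chi+\delta\gamma)_+$. By (T), solve $P^s(A)=c\,\Omega$ in $L+\delta\gamma$, with $c>0$ and $A\in\Gamma_s$. Write $A+[D]=\pi^*\chi+\delta\gamma+dd^c\psi$ with $\sup\psi=0$.

The maximum of $\psi$ occurs off $D$, and there $A\le\pi^*\chi+\delta\gamma$. Since $P^s$ is monotone on $\Gamma_s$, we get $c<1$. Thus $P^s(L+\delta\gamma)\le\int\Omega$. Take the infimum over $\Omega$ and let $\delta\to0$.

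Any $L^1$ limit of the functions $\psi$ as $\delta\to0$ is $\pi^*(\chi+K\omega)$-psh. It descends to $X$ and lies in $\mathcal S_s$ by Lemma 2. ∎

The next proof adapts the duality method of Lamari, Chiose and Popovici [Po].

**Proposition 7.** *Let $v\in\mathcal S_s$. Then $\mathcal S(\mathcal C_s+\tau\omega)\neq\emptyset$ for some $\tau>0$. If $f((\chi_v)_{ac})>s$ on a set of positive measure, then $\mathcal S(\Gamma_s+\tau\omega)\ne\emptyset$ for some $\tau>0$.*

*Proof.* For the first assertion take $\mathcal K=\mathcal C_s$ and $0<e<\min(e_0,e_1)$. For the second take $\mathcal K=\Gamma_s$ and $e=0$. In both cases we can fix $0<a<\int P^s((\chi_v)_{ac})+e\beta^n$.

Let $0<\varepsilon\le1$, and apply Theorem 3 with background form $\chi+\varepsilon\omega$. We obtain an $s$-approximable class $L=\pi^*(\alpha+\varepsilon\beta)-\{D\}$ with $P^s(L)+e\beta^n>a$. The class $L+K\pi^*\beta$ is nef and is dominated by the nef class $\pi^*(\alpha+(K+1)\beta)$. Hence $nP^s_{n-1}(L)\cdot\pi^*\beta<C_0$, with $C_0>0$ independent of $\varepsilon$. Put $\tau_0=a/C_0$.

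Let $\mathcal A$ be the weakly closed convex set of real currents $S\ge-K\omega$, not necessarily closed, with $S_{ac}\in\mathcal K$. Let $\mathcal E$ be the affine space of closed currents in $\alpha+(\varepsilon-\tau_0)\beta$. It suffices to show that $\mathcal A\cap\mathcal E\ne\emptyset$, and then to take $\varepsilon<\tau_0$.

Suppose they are disjoint. The mass against $\omega^{n-1}$ is constant on $\mathcal E$, and subsets of $\mathcal A$ with bounded mass are relatively compact. So $\mathcal A-\mathcal E$ is closed. Hahn–Banach gives a smooth nonzero $(n-1,n-1)$-form $\Omega\ge0$ with $dd^c\Omega=0$ and
$$\int S\wedge\Omega>\int(\chi+(\varepsilon-\tau_0)\omega)\wedge\Omega\qquad\text{for all }S\in\mathcal A.\tag{6}$$

Work on $(Y,\omega_\delta)$ with $\delta$ small, and put $\Upsilon=\omega_\delta\wedge\pi^*\Omega$. By (T), solve
$$P^s(A)+e\,\omega_\delta^n=c\,\Upsilon,\qquad A\in L+\delta\gamma .$$
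Then $c\int\Upsilon>a$. Define the function $\varrho=c\Upsilon/(nP^s_{n-1}(A)\wedge\omega_\delta)\ge0$.

As long as $A-t\omega_\delta\in\mathcal C_s$, the quantity $P^s(A-t\omega_\delta)$ is convex in $t$. It is therefore at least $-e\,\omega_\delta^n$ for $0\le t\le\varrho$. By Lemma 1(d), this segment cannot reach $\partial\mathcal C_s$. Hence $S_\delta=A-\varrho\,\omega_\delta$ lies in $\mathcal K$. By Cauchy–Schwarz,
$$\int\varrho\,\Upsilon\ge\frac{c(\int\Upsilon)^2}{\int nP^s_{n-1}(A)\wedge\omega_\delta}\ge\tau_0\int\Upsilon .$$
Since $D$ is effective and $dd^c\Omega=0$,
$$\int A\wedge\pi^*\Omega\le\int(\chi+\varepsilon\omega)\wedge\Omega+O(\delta).$$
The forms $S_\delta$ have bounded mass. By Lemma 2, the push-forward of a weak limit lies in $\mathcal A$. The last two inequalities show that it violates (6). ∎

From now on we define, following Liu's approach to the J-equation,
$$s_*=\sup\{s:\mathcal S_s\ne\emptyset\}.$$
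We will check that this agrees with the number in Theorem B. The set is nonempty, by admissibility in (M) and by Lemmas 5 and 6 in (H). If $\mathcal S_s\neq\emptyset$, averaging gives $(\alpha\cdot\beta^{n-1}/\beta^n)\,\omega\in\Gamma_s$, so $s_*<\infty$. By compactness, there is $u_*\in\mathcal S_{s_*}$ with $\sup u_*=0$. Put $T_*=\chi_{u_*}$.

Call a tame function $\rho\le0$ a *barrier* if $\rho\in\mathcal S(\mathcal C_{s_*}+\tau\omega)$ for some $\tau>0$.

**Proposition 8.** *We have $\mathcal S_{s_*}=u_*+\mathbb R$ and $f((T_*)_{ac})=s_*$ almost everywhere. For each $r<s_*$ there is a barrier in $\mathcal S_r$. In (H), $s_*$ is the supremum of $\mu(L)$ over semistable $L$.*

*Proof.* By Proposition 7 and Lemma 1(b), every element of $\mathcal S_{s_*}$ has $f=s_*$ almost everywhere. Apply this to $\log(e^{u_*}+e^v)$, where $v\in\mathcal S_{s_*}$. Since $f$ increases strictly in every nonzero semipositive direction, (4) gives $\partial(u_*-v)=0$ almost everywhere. As $u_*-v\in W^{1,1}$, it is constant.

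By Proposition 7, there is $v_1\in\mathcal S(\mathcal C_{s_*}+\tau\omega)$. For small $\eta$, Lemma 1(c) gives
$$(1-\eta)u_*+\eta v_1\in\mathcal S\big((\Gamma_r\cap\mathcal C_{s_*})+\eta\tau\omega\big).$$
Theorem 3 now yields a barrier $\rho\in\mathcal S_r$.

In (H), Lemmas 5 and 6 show that an $s$-nef class can exist only for $s\le s_*$. In particular, $\mu(L)\le s_*$ for semistable $L$. Conversely, the barrier above has $q(L_\rho)>0$ and $\mu(L_\rho)\ge r$, and $\chi_\rho\in\mathcal C_{s_*+\delta}$ for some $\delta>0$. So $L_\rho$ is $s$-nef for $s=\min(\mu(L_\rho),s_*+\delta)$. This forces $s=\mu(L_\rho)$, and $L_\rho$ is semistable. Let $r\uparrow s_*$. ∎

## 5. A second-order estimate

Let $G$ be $g\circ f$ or, in (H), the operator
$$G^s(A)=\max\{\tau:A-\tau\omega\in\Gamma_s\}.$$
The latter is defined for all $A$, and we use it when $\alpha$ has no admissible form. Each $G$ is smooth, elliptic and concave. Subscripts on $G$ and $f$ denote derivatives in the eigenvalues.

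**Lemma 9.** *Suppose that $G(\lambda)$ stays in a compact subset of the range of $G$. Then there are $K$ and $C$ such that $\lambda_n+K\ge1$ and, whenever $\lambda_1\ge C$:*

1. *$C^{-1}\lambda_1^{-2}\le G_1\le C\lambda_1^{-1}$;*
2. *$(\lambda_i+K)G_i\ge(\lambda_1+K)G_1$ for all $i$;*
3. *$\displaystyle\sum G_{ij}\xi_i\bar\xi_j\le-\frac{G_1|\xi_1|^2}{\lambda_1+K}+\frac C{\lambda_1}\Big|\sum G_i\xi_i\Big|^2$ for all $\xi\in\mathbb C^n$.*

*Proof.* We may take $\xi$ real. In (M), $F=1/f=\sum c_k\sigma_k(1/\lambda)$ is a positive combination of monomials. So $-F$ and $-\log F$ are symmetric concave functions of $\log\lambda$. This gives 2 and 3.

The upper bound in 1 follows from $-\lambda_1F_1\le F$. For some $k$ with $c_k>0$, the product of the $k$ largest numbers $1/\lambda_j$ is bounded below. So is the product of the $k-1$ largest, which does not involve $\lambda_1$. This gives the lower bound.

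In (H), first take $G=f$. Then $f_i=(1+f^2)/(1+\lambda_i^2)$, which gives 1. Property 2 holds because $(x+K)/(1+x^2)$ is positive on $[1-K,\infty)$ and eventually decreases to zero.

Put $x=\lambda_1$ and $c=\cot\sum_{j>1}\operatorname{arccot}\lambda_j$. Then $f=(xc-1)/(x+c)$ is increasing in $c$. The function $c$ is concave, and it is bounded when $x$ is large. With primes denoting derivatives in the direction $\xi$, differentiation gives
$$f''\le-\frac{2\big((\xi_1+c')^2+(c\xi_1-xc')^2\big)}{(x+c)^3},\qquad |c'|\le C\big(|f'|+x^{-2}|\xi_1|\big).$$
Since $f_1=(1+c^2)/(x+c)^2$, for large $x$ we obtain
$$f''\le-\frac{3f_1\xi_1^2}{2x}+\frac{C(f')^2}{x}.\tag{7}$$
This proves 3.

For $G=G^s$, evaluate $f$ at $\lambda-G(\lambda)\mathbf 1$, where $f=s$ and $\sum f_j$ is bounded above and away from zero. Then $G_i=f_i/\sum f_j$, so 1 and 2 follow as before. Also $G''=f''/\sum f_j$, where $f$ is differentiated in the direction $\xi-G'\mathbf 1$. In that direction $f'=0$, so (7) and Young's inequality give 3. ∎

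Let $\chi$ lie in the domain of $G$, and consider
$$\dot u=G(\chi_u)-H(u),\qquad H(u)=\sigma+ae^{ku},\qquad u|_{t=0}=0.\tag{8}$$
We assume either $a=\sigma=0$, or else $a,k>0$ and $\max_XG(\chi)\le\sigma+a<\sup G$.

Let $\mathcal L$ be the linearization of $G$ and put $\square=\partial_t-\mathcal L$. Then $\square\dot u=-H'\dot u$. If $a>0$, the maximum principle gives $\min\dot u|_{t=0}\le\dot u\le0$, and hence $u\le0$. In both cases $\dot u$ is bounded and $G(\chi_u)$ stays in a compact subset of the range of $G$, independently of $t$ and $k$.

**Proposition 10.** *Let $\rho$ be tame and $y(t)$ a $C^1$ function. Suppose there are $\varepsilon>0$ and $R\ge0$ such that*
$$G(\chi_\rho-\varepsilon\omega+R\Pi)\ge\sigma+y'(t)+\varepsilon\tag{9}$$
*on $X\setminus Z_\rho$, for all $t$ and all rank-one projections $\Pi$. Put $\phi=u-\rho-y$. If $a>0$, assume that $k$ is sufficiently large. Then, with $C$ and $N$ independent of $T$,*
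$$\lambda_1(\chi_u)\le C\exp\Big(N\big(\phi-\inf_{X\times[0,T]}\phi\big)\Big)\quad\text{on }(X\setminus Z_\rho)\times[0,T].$$

*Proof.* The function $Q=\log(\lambda_1+K)+N_1\dot u^2-N\phi$ attains its maximum off $Z_\rho$. It suffices to bound $\lambda_1$ there, so suppose that $t>0$ and $\lambda_1$ is large. Choose normal coordinates that diagonalize $A=\chi_u$ at this point. Replace $\lambda_1+K$ by its smooth lower bound $\Lambda=A_{1\bar1}/\omega_{1\bar1}+K$. Put $\mathcal G=\sum G_i$ and $\xi_i=\nabla_1A_{i\bar i}$.

Differentiate (8) twice. Using $dA=0$ and dropping some nonpositive terms, we get
$$\square\Lambda\le\sum G_{ij}\xi_i\bar\xi_j-\sum_{i>1}\frac{G_i-G_1}{\lambda_1-\lambda_i}|\Lambda_i|^2-H'u_{1\bar1}-H''|u_1|^2+C\Lambda\mathcal G .$$
By Lemma 9(2), each quotient is at least $G_i/\Lambda$; at equal eigenvalues it is understood as a limit. Moreover $\xi_1=\Lambda_1$ and $\sum G_i\xi_i=\dot u_1+H'u_1$. Lemma 9(3) therefore gives
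$$\square\log\Lambda\le\frac{C}{\Lambda^2}\big(|\dot u_1|^2+H'^2|u_1|^2\big)-\frac{H''|u_1|^2}{\Lambda}-\frac{H'}2+C\mathcal G .$$
Since $H'^2\le aH''$, the terms in $|u_1|^2$ have nonpositive sum for large $\Lambda$. Also $\square\dot u^2\le-2G_1|\dot u_1|^2$. By Lemma 9(1), a suitable $N_1$ gives
$$\square(\log\Lambda+N_1\dot u^2)\le C\mathcal G-\tfrac k2ae^{ku}.$$

Now take $\Pi$ in the first coordinate direction. Concavity and (9) give
$$\square\phi\ge\varepsilon+\varepsilon\mathcal G-RG_1-ae^{ku},$$
and $RG_1\le\varepsilon/2$ for large $\lambda_1$. Choose $N\ge C/\varepsilon$ and $k\ge2N$. Then $\square Q<0$, which is impossible at the maximum. ∎

Where $\lambda_1$ is bounded, (8) is concave and uniformly parabolic. The complex parabolic Evans–Krylov estimate [Chu] and Schauder theory then give interior bounds on all derivatives. Taking $\rho=0$, $R=0$ and $y=-Ct$ shows that (8), with $k$ large, has a smooth solution for all $t\ge0$. In particular, so does (1).

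## 6. The limiting distribution of the slope

In this section $\chi$ is admissible and $u$ solves (1). A variation $h$ of $u$ changes $p$ and $q$ by $dd^ch\wedge p'$ and $dd^ch\wedge q'$, where $p'$ and $q'$ are closed forms. By (3), the form $\Xi=p'-fq'=nP^f_{n-1}$ is positive definite. Put
$$\langle h_1,h_2\rangle=\operatorname{Re}(i\partial h_1\wedge\bar\partial h_2)\wedge\Xi,\qquad E_\Phi=\int_X\Phi(f)\,q .$$
For smooth $\Phi$, integration by parts gives
$$\delta E_\Phi(h)=\int dd^ch\wedge\big(\Phi'p'+(\Phi-f\Phi')q'\big)=-\int\Phi''(f)\langle f,h\rangle .\tag{10}$$
Taking $h=\dot u=g(f)$ shows that $E_\Phi$ is nonincreasing when $\Phi$ is convex. Since $f$ stays in a compact interval, the measures $f_*q$ converge weakly to a measure $\nu_\infty$. Taking $\Phi=x^2$ gives
$$\int_0^\infty\!\!\int_X\langle f,f\rangle\,dt\le C.\tag{11}$$

**Proposition 11.** *The measure $\nu_\infty$ does not depend on the admissible initial form. Consequently $\int\Phi\,d\nu_\infty=\inf_AE_\Phi(A)$ for every convex $\Phi$.*

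*Proof.* Join two initial potentials by a segment, and let $u^r$, $0\le r\le1$, be the corresponding flows. All constants below are uniform in $r$. The function $h=\partial_ru^r$ satisfies $\dot h\,q=g'(f)\,dd^ch\wedge\Xi$, so it is bounded by the maximum principle. We have
$$\frac d{dt}\int h^2q=\int2hg'(f)\,dd^ch\wedge\Xi+\int h^2dd^cg(f)\wedge q'.$$
Integrate by parts, using $d\Xi=-df\wedge q'$. The two terms containing $q'$ cancel, which leaves
$$\frac d{dt}\int h^2q=-2\int g'\langle h,h\rangle-2\int hg''\langle f,h\rangle\le-c\int\langle h,h\rangle+C\int\langle f,f\rangle .$$
By (11), $\int_0^\infty\!\int\langle h,h\rangle\,dt\le C$. Then (10) and Cauchy–Schwarz give $\int_0^\infty|\partial_rE_\Phi|\,dt\le C$ for smooth $\Phi$. So $E_\Phi(u^1_t)-E_\Phi(u^0_t)$ is integrable in $t$, and its limit is zero.

The last assertion follows by monotonicity, starting the flow at any $A$. General convex functions are locally uniform limits of smooth convex ones. ∎

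## 7. Regularity and convergence

Take $a=\sigma=0$ in (8). If $\chi$ is admissible, let $G=g\circ f$ and $\sigma_*=g(s_*)$. If $\alpha$ has no admissible form, let $G=G^{s_*}$ and $\sigma_*=0$. By §§2–4, the set $\mathcal S(\{G\ge c\})$ is empty for $c>\sigma_*$, equals $u_*+\mathbb R$ for $c=\sigma_*$, and contains a tame function for $c<\sigma_*$. For a tame $w$ in this set, the minimum principle shows that
$$\inf_X(u_t-w)-ct\quad\text{is nondecreasing.}\tag{12}$$
Put $M(t)=\sup_Xu_t$. Since $\chi_{u_t}\ge-K\omega$, we have $\|u_t-M(t)\|_{L^1}\le C$.

**Step 1: the speed.** By (12), $\liminf M(T)/T\ge\sigma_*$. Put $\bar u_T=T^{-1}\int_0^Tu_t\,dt$. Concavity gives $G(\chi_{\bar u_T})\ge u_T/T$.

If $M(T)/T\to c$ along a sequence, then $u_T/T\to c$ in measure. By Lemma 2, every limit of $\bar u_T-\sup\bar u_T$ along that sequence lies in $\mathcal S(\{G\ge c\})$. Hence
$$M(T)/T\to\sigma_*,\qquad \bar u_T-\sup\bar u_T\to u_*\ \text{ in }L^1 .$$

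**Step 2: uniform estimates.** Let $\rho$ be any barrier. By Lemma 1(b), there are $\varepsilon,R>0$ with $G(\chi_\rho-\varepsilon\omega+R\Pi)\ge\sigma_*+2\varepsilon$. Fix $T_0$ with $M(T_0)/T_0\le\sigma_*+\varepsilon$. The comparison principle gives $M(t+T_0)\le M(t)+M(T_0)$. Therefore
$$y(t)=\frac1{T_0}\int_t^{t+T_0}M$$
satisfies $y'\le\sigma_*+\varepsilon$ and $|y-M|\le C$. So Proposition 10 applies.

As in [SW, Sun], the second-order estimate yields a lower bound for $\phi$. Consider a time at which $\phi_0=\inf_{X\times[0,T]}\phi$ is attained, and put $h=e^{-N(\phi-\phi_0)}$ at that time. Then $\max h=1$, and off $Z_\rho$,
$$\Delta h\ge-Nh\,\Delta\phi\ge-Nnh(\lambda_1+K)\ge-C .$$
Since $h$ is bounded and continuous, the inequality $\Delta h\ge -C$ extends across $Z_\rho$. The mean value inequality gives $\int h\,\omega^n\ge c>0$. Hence $u-y\le\phi\le\phi_0+C$ on a set whose measure is bounded below. The $L^1$ bound now gives $\phi_0\ge-C$. Thus, for all $t$,
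$$\rho-C\le u_t-M(t)\le0,\qquad\lambda_1(\chi_{u_t})\le Ce^{-N\rho}.\tag{13}$$

Fix one barrier and put $Z=Z_\rho$. By (13), the functions $u_t-M(t)$ are bounded in $C^\infty_{\rm loc}(X\setminus Z)$, and so are their time averages. By Step 1, $u_*$ is smooth off $Z$. With Proposition 8, this proves parts 1 and 2 of Theorem B.

**Step 3: convergence.** Let $G=g\circ f$ and $t_j\to\infty$. Along a subsequence, $u_{t_j+t}-M(t_j)$ converges to some $U_t$, locally smoothly on $(X\setminus Z)\times\mathbb R$ and in $L^1(X)$ for each $t$. By (11), $f(\chi_{U_t})$ is constant in space. So $\chi_{U_t}$ is stationary, and $U_t=U_0+g(s)t$ for a constant $s$. Since $U_0\in\mathcal S_s$, we have $s\le s_*$.

For $r<s_*$, take a barrier $\rho_r\in\mathcal S_r$. Then (12) and (13) give $U_t\ge\rho_r-C_r+g(r)t$ for all $t\ge0$, so $s\ge r$. Hence $s=s_*$ and $U_0=u_*$. This proves the convergence in part 3.

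The numerical description of $s_*$ in (M) and the equality $s_*=\max\operatorname{supp}\nu$ are proved in §8.

*Remark.* The current $T_*$ is also the only solution $T$ of the non-pluripolar equation that is bounded below by a smooth form and satisfies the cone condition $T_{ac}\in\mathcal C_{s_*}$. In (H) on surfaces, this is the condition $T\ge s_*\omega$ of [DMS]. Indeed, for a Kähler current $S$, the absolutely continuous part of $\langle S^k\rangle\wedge\omega^{n-k}$ is $S_{ac}^k\wedge\omega^{n-k}$ [Liu, §2]. Applying this to $T+K\omega$ gives $P^{s_*}(T_{ac})=0$, so $T_{ac}\in\Gamma_{s_*}$.

## 8. Identification of the limiting measure

Let $\chi$ be admissible. By Proposition 11,
$$W(s):=\int(x-s)_+\,d\nu_\infty(x)=\inf_A\int_XP^s(A)_+ .$$
The function $W$ is continuous and $W''=\nu_\infty$. Parts 1 and 2 of Theorem A therefore follow from $W=\mathcal V$, which we now prove.

Let $\mathcal V_0(s)$ be the supremum of $0$ and the numbers $P^s(L_w)$ for tame $w\in\mathcal S_s$. Then $\mathcal V_0\le\mathcal V$.

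**Proposition 12.** *We have $W\le\mathcal V_0$ and $\inf_A\max_Xf(A)\le s_*$.*

*Proof.* For $r\in I$, run (8) with $G=g\circ f$, $\sigma=g(r)$, $a>0$ and $k$ large. This is a parabolic analogue of Berman's penalization [Be]. Since $\dot u\le0$, we have $g(f)\le g(r)+ae^{ku}$, and hence
$$P^r(\chi_u)_+\le Ce^{ku}\,q(\chi_u).\tag{14}$$
Either $u_t\to-\infty$ uniformly, or $u_t$ decreases to a quasi-psh function $u_\infty$. In the second case $\int_0^\infty\|\dot u\|_{L^1}dt<\infty$. Since $G(\chi_u)\ge g(r)+\dot u$, Lemma 2 then gives $u_\infty\in\mathcal S_r$.

For $r>s_*$ the second case is impossible, so $\limsup_t\max_Xf(\chi_{u_t})\le r$. This proves the last assertion and shows that $W=0$ on $[s_*,\infty)$.

Now fix $s<s_*$. Among the tame functions in $\bigcup_{s'>s}\mathcal S_{s'}$, choose one, $\rho\in\mathcal S_{s'}$, whose pole set is minimal under inclusion. This is possible by the descending chain condition for analytic sets. Fix $r\in(s,s')$.

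We claim that every $v\in\mathcal S_r$ equals $-\infty$ on $Z_\rho$. Corollary 4, applied to $\log(e^v+e^\rho)$, gives a tame function in some $\mathcal S_{s''}$, $s''>s$, whose poles lie in $Z_\rho\cap\{v=-\infty\}$. The claim follows from minimality.

As in Corollary 4, replacing $\rho$ by $(1-\eta)\rho$ ensures that $G(\chi_\rho-\varepsilon\omega)\ge g(r)+\varepsilon$ for some $\varepsilon>0$. This does not change the poles. For large $C$, the function $\rho-C$ is then a negative subsolution of (8), so $u_t\ge\rho-C$. Proposition 10, with $y=0$ and $R=0$, shows that $u_t\to u_\infty\in\mathcal S_r$ locally smoothly off $Z_\rho$.

By the claim, $u_\infty=-\infty$ on $Z_\rho$. Given $b>0$, monotonicity and compactness provide an open neighbourhood $U$ of $Z_\rho$ on which $u_t<-b$ for all large $t$. Use (14) on $U$ and smooth convergence on $X\setminus U$. With Corollary 4, we obtain
$$W(r)\le\int_{X\setminus U}P^r(\chi_{u_\infty})+Ce^{-kb}q(\alpha)\le\mathcal V_0(s)+Ce^{-kb}q(\alpha).$$
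Let $b\to\infty$ and then $r\downarrow s$. ∎

**Proposition 13.** *For every subclass $L$, every $s\in I$ and every smooth $\chi\in\alpha$, we have $P^s(L)\le\int_XP^s(\chi)_+$. Hence $\mathcal V\le W$.*

*Proof.* *Case (H).* By Lemma 5, $L+\delta\gamma$ contains an admissible form on $(Y,\omega_\delta)$. Apply Proposition 12 to this class:
$$P^s(L+\delta\gamma)\le W_{L+\delta\gamma}(s)\le\mathcal V_{0,\,L+\delta\gamma}(s).$$
Each class in the last supremum is $s$-approximable, and is the pull-back of $\pi^*\alpha+\delta\gamma$ minus an effective divisor. So Lemma 6, applied on $(Y,\omega_\delta)$, bounds the supremum by $\int_YP^s(\pi^*\chi+\delta\gamma)_+$. Let $\delta\to0$.

*Case (M).* Take a Kähler form $A_0\in L+\delta\gamma$, and write $A_0+[D]=\pi^*\chi+\delta\gamma+dd^c\ell$. Let $\psi$ be the envelope of the $A_0$-psh functions below $-\ell$. These functions are uniformly bounded above, so $-\ell$ can be replaced by a smooth truncation without changing the envelope or its contact set.

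By [To], $\psi\in C^{1,1}$. Put $A=A_0+dd^c\psi\ge0$. Almost everywhere on the contact set, $A=\pi^*\chi+\delta\gamma$. Off it, $A^n=0$, and so $P^s(A)\le0$. Integrate and let $\delta\to0$. ∎

Thus $W=\mathcal V_0=\mathcal V$ and $\nu_\infty=\nu$. It remains to locate the endpoints of the support.

**The upper endpoint.** If $s<r<s_*$, a barrier in $\mathcal S_r$ shows that $\mathcal V(s)>0$. So $\mathcal V(s)>0$ exactly when $s<s_*$. With Proposition 12 and the formula for $W$, this gives
$$\max\operatorname{supp}\nu=s_*=\inf_A\max_Xf(A).$$
In (M) it also shows that $s_*$ is the supremum of $\mu(L)$ over big and nef $L$. This completes the proof of Theorem B.

**The lower endpoint.** Put $s_0=\sup_A\min_Xf(A)$. Part 2 of Theorem A, with $\Phi=(s-x)_+$ and $s<s_0$, gives $\operatorname{supp}\nu\subset[s_0,\infty)$.

Suppose that $s_0<s<\min\operatorname{supp}\nu$. Then $\mathcal V(r)=P^r(\alpha)$ for $r$ near $s$. Choose tame $w_j\in\mathcal S_s$, with $\sup w_j=0$ and $\pi_j^*\chi_{w_j}=\chi_j'+[D_j]$, such that $P^s(L_{w_j})\to P^s(\alpha)$. The affine functions $d_j(r)=P^r(\alpha)-P^r(L_{w_j})$ are nonnegative near $s$ and tend to zero at $s$. Hence they tend to zero for every $r$.

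We claim that $(\pi_j^*\kappa-\{D_j\})^n\to\kappa^n$, where $\kappa$ is the Kähler class $\alpha$ in (M) and $\alpha+K\beta$ in (H). In (M) this says that $d_j(0)\to0$. In (H), fix $r<r'<\min(s,\min f(\chi))$. By (3), $P^r_{n-1}(A)\ge c(A+K\omega)^{n-1}$ on $\Gamma_{r'}$. With $A_t=(1-t)\chi_j'+t\pi_j^*\chi$, convexity and continuity give
$$d_j(r)=n\int_0^1\!\!\int_{D_j}P^r_{n-1}(A_t)\,dt\ge c\big(\kappa^n-(\pi_j^*\kappa-\{D_j\})^n\big)\ge0 .$$
This proves the claim.

The upper regularization of $\log\sum_j2^{-j}e^{w_j}$ lies in $\mathcal S_s$. By Corollary 4, it lies below a tame $w\in\mathcal S_{s'}$ with $s'>s_0$. By the definition of $s_0$, the function $w$ has a pole $x$. So the Lelong numbers of all the $w_j$ at $x$ are bounded below by a positive constant.

Blow up $x$, with exceptional divisor $E$, and take $c>0$ small. Each $w_j$ then defines a positive current in the Kähler class $\kappa-c\{E\}$. The absolutely continuous Monge–Ampère mass of this current is at most the volume of that class. Thus $(\pi_j^*\kappa-\{D_j\})^n\le\kappa^n-c^n$, which contradicts the claim. This completes the proof of Theorem A. ∎

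**Example.** For the J-flow on a surface, $P^s(L)=(L-s\beta)^2-s^2\beta^2$, and $L_w-s\beta$ is nef for tame $w\in\mathcal S_s$. The equality $\mathcal V=\mathcal V_0$ and the Zariski decomposition of $\alpha-s\beta$ give
$$\nu=\frac{d^2}{ds^2}\Big(\operatorname{vol}(\alpha-s\beta)-s^2\beta^2\Big)_+ .$$
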